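\documentclass[11pt, letterpaper, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bismut Hermitian Einstein metrics on connected sums]{Bismut Hermitian Einstein metrics on connected sums of products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $r\ge 1$ the manifolds $(r-1)(S^2\times S^4)\,\#\,r(S^3\times S^3)$ and $S^1\times r(S^2\times S^3)$ carry pluriclosed metrics with vanishing Bismut Ricci form. On the first family the metrics are generalized K\"ahler. Hence compact non-K\"ahler threefolds with such metrics have infinitely many diffeomorphism types, even when simply connected. This answers a question of Streets. The metrics are built from translating solitons of the mean curvature flow in $\RR^{2,2}$.
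\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Recall the situation in K\"ahler geometry. A compact K\"ahler manifold with vanishing first Chern class carries Ricci-flat metrics, which one finds by solving one equation for a potential. In complex dimension three Yau conjectured that these manifolds have only finitely many diffeomorphism types.

In this paper the K\"ahler condition $d\omega=0$ is relaxed to $dd^c\omega=0$, and the Levi-Civita connection is replaced by the Bismut connection. The metrics whose Bismut Ricci form vanishes are called \emph{Bismut Hermitian Einstein} (BHE). They are the stationary points of the pluriclosed flow \cite{GJS}. Compact non-K\"ahler examples are scarce. In complex dimension three there are the quotients of the Bismut-flat groups $SU(2)\times SU(2)$ and $SU(2)\times\RR\times\CC$, for which rigidity results were proved by Apostolov--Barbaro--Lee--Streets \cite{ABLS}. There are also the examples on $S^3\times S^3$ and $S^1\times S^2\times S^3$ of Apostolov--Lahdili--Lee \cite{ALL}, which extend solutions from the physics literature \cite{CGMS}.

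Streets \cite{St} studied the possible topologies of BHE threefolds and was led to the two families
\begin{equation}\label{families}
M_r:=(r-1)(S^2\times S^4)\,\#\,r(S^3\times S^3),\qquad M_r':=S^1\times r(S^2\times S^3),
\end{equation}
where $rN$ is the connected sum of $r$ copies of $N$. He asked whether the analog of Yau's conjecture holds for BHE threefolds with free abelian fundamental group.\footnote{Some restriction on the fundamental group is needed, because $S^3\times S^3$ has infinitely many free quotients.} On $M_r$, Grantcharov--Grantcharov--Poon \cite{GGP} had constructed pluriclosed metrics, and also different, non-pluriclosed metrics with vanishing Bismut Ricci form. On $M'_r$, as pointed out in \cite{St}, no general construction of pluriclosed metrics was known.

Our main result is Thm.~\ref{main}: \emph{all the manifolds \eqref{families} carry BHE metrics}. So the answer to the question is negative. On $M_r$ the metrics are moreover generalized K\"ahler, and both underlying Hermitian structures are BHE. Generalized K\"ahler structures on blow-ups of products of spheres, with no condition on the curvature, were obtained by van der Leer Dur\'an \cite{LD}.

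The proof has three parts. First, a spacelike surface in $\RR^{2,2}$, together with a suitable linear projection, determines a pluriclosed metric in complex dimension three. The metric is BHE if the surface is a translating soliton whose velocity lies in the kernel of the projection (Prop.~\ref{ricci}). Second, if the surface has the right behaviour along the edges of a polygon, the metric extends to a compact manifold (Prop.~\ref{compact}). Third, for gradient graphs the soliton equation is a scalar equation, and we solve it by resolving the singularity of $(S^3\times S^3)/\ZZ_r$ (Thm.~\ref{exist}). One and the same surface yields both $M_r$ and $M'_r$, through two different projections.

Several ingredients come from earlier work. Our metrics have the torus bundle form used in \cite{GGP}. Encoding special metrics by submanifolds of an indefinite vector space is an idea used by Donaldson \cite{Do2} for $G_2$-structures. Our scalar equation is of the type studied by Warren \cite{Wa}, and a local link between toric generalized K\"ahler solitons and toric K\"ahler solitons appears in \cite{ABSU}. The dilogarithmic potential for $S^3$ goes back to \cite{RSS}. The gluing follows the scheme of \cite{AP,Do1}.\\

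\textbf{Plan of the paper:} Section \ref{review} fixes conventions. Section \ref{local} contains the local construction and Section \ref{poly} the compactification. In Section \ref{pde} we solve the scalar equation. In Section \ref{sums} we prove the main theorem.

\section{Review of pluriclosed metrics}\label{review}

Let $(M,J,g)$ be a Hermitian manifold of complex dimension $n$ with fundamental form $\omega$. We let $J$ act on forms as the algebra automorphism that multiplies $(1,0)$-forms by $-i$. Thus $Jdz=d\theta$ and $Jd\theta=-dz$ if $z+i\theta$ is holomorphic. For a function $f$ we have $d^cf=Jdf$, and $d^c\omega=Jd\omega$.

The \emph{Bismut connection} is the unique connection preserving $g$ and $J$ whose torsion is a 3-form. The \emph{Bismut Ricci form} $\rho^B$ is the curvature it induces on the canonical bundle, viewed as a real 2-form.

\begin{defi}
The Hermitian structure is \emph{pluriclosed} if $dd^c\omega=0$. It is \emph{BHE} if in addition $\rho^B=0$.
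\end{defi}

The Lee form $\vartheta$ is defined by $d\omega^{n-1}=\vartheta\wedge\omega^{n-1}$. If $\Phi$ is a local holomorphic volume form then, up to a sign depending on conventions,
\begin{equation}\label{rhoB}
\rho^B=dJ(\vartheta+d\log|\Phi|).
\end{equation}
This is the standard relation between the Chern and Bismut Ricci forms, see \cite{AI}.

\begin{defi}[\cite{Gu}]
A \emph{generalized K\"ahler structure} is a metric $g$ with two orthogonal complex structures $J_\pm$ such that $d^c_+\omega_+=-d^c_-\omega_-$ and this 3-form is closed.
\end{defi}

\section{The case of spacelike surfaces}\label{local}

Let $\RR^{2,2}=\{(x,y)\in\RR^2\times\RR^2\}$ with the quadratic form $Q=|x|^2-|y|^2$. We write $Q$ also for the associated bilinear form. Indices $a,b,c,d$ take the values $1,2$. In this section repeated indices are summed.

\begin{defi}
A \emph{projection} is a pair of linear maps $z,p:\RR^{2,2}\to\RR^2$ such that $z$ is onto and $Q=-|p|^2$ on the plane $\Pi:=\ker z$. The \emph{standard} projection is $z=x$, $p=y$.
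\end{defi}

Fix a projection and an immersed surface $X:\Sigma\to\RR^{2,2}$ which is \emph{spacelike}, i.e. whose induced metric $G$ is positive definite. Since $Q\le0$ on $\Pi$, the tangent planes are transverse to $\Pi$. So $z_1,z_2$ restrict to local coordinates on $\Sigma$. Denoting derivatives in these coordinates by subscripts, we have $G_{bc}=Q(X_b,X_c)$ and $X_{bc}\in\Pi$.

We make $\Sigma\times\RR^2$ into a complex surface with holomorphic coordinates $z_b+i\theta_b$. On $\Sigma\times\RR^2\times\RR^2$, with coordinates $\psi_a$ on the last factor, we put
\begin{equation}\label{ansatz}
\begin{gathered}
\beta:=G_{bc}\,dz_b\wedge d\theta_c=Q(dX\wedge d^cX),\qquad \eta_a:=d\psi_a+d^cp_a,\\
\omega:=\beta+\eta_1\wedge\eta_2.
\end{gathered}
\end{equation}
Let $J$ be the almost complex structure whose $(1,0)$-forms are spanned by $dz_b+id\theta_b$ and $\eta_1+i\eta_2$. Then $\omega$ is a positive $(1,1)$-form. The pair $(J,\omega)$ is invariant under translations of $(\theta,\psi)$. It does not change if we apply the same linear automorphism to $z$ and $\theta$.

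\begin{lemma}\label{skt}
$J$ is integrable and $\omega$ is pluriclosed. Further
\begin{equation}\label{torsion}
d^c\omega=-Q(d^cX\wedge dd^cX)-d\eta_a\wedge\eta_a.
\end{equation}
\end{lemma}

\begin{proof}
The form $dd^cX=X_{bc}\,dz_b\wedge d\theta_c$ has type $(1,1)$ and takes values in $\Pi$. Hence $d\eta_a=p_a(dd^cX)$ has type $(1,1)$, and $J$ is integrable. We have
$$d\omega=-Q(dX\wedge dd^cX)+d\eta_1\wedge\eta_2-d\eta_2\wedge\eta_1.$$
Applying $J$ and using $J\eta_1=\eta_2$, $J\eta_2=-\eta_1$ gives \eqref{torsion}. Therefore $dd^c\omega=-Q(dd^cX\wedge dd^cX)-d\eta_a\wedge d\eta_a$. This vanishes because $Q=-|p|^2$ on $\Pi$.
\end{proof}

\begin{defi}
$X$ is a \emph{translator} with velocity $\kappa\in\RR^{2,2}$ if the trace of its second fundamental form equals the normal component of $\kappa$.
\end{defi}

\begin{remark}\label{tau}
This notion does not involve the projection. Given a projection, set $\tau:=G^{bc}X_{bc}\in\Pi$. The normal component of $\tau$ is the trace of the second fundamental form, and $\Pi$ contains no nonzero tangent vector. So, for $\kappa\in\Pi$, the surface is a translator with velocity $\kappa$ if and only if $\tau\equiv\kappa$.
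\end{remark}

\begin{prop}[Translators give BHE metrics]\label{ricci}
If $X$ is a translator whose velocity lies in $\Pi$, then $(J,\omega)$ is BHE.
\end{prop}

\begin{proof}
We compute the Lee form. Let $A$ be a symmetric matrix, $\Omega=A_{bc}\,dz_b\wedge d\theta_c$ and $\gamma=\gamma_b\,dz_b$. Diagonalizing $A$ with respect to $G$ at a point, one sees that
$$\Omega\wedge\beta=\tfrac12G^{bc}A_{bc}\,\beta^2,\qquad
\gamma\wedge\Omega=\big(G^{cd}A_{cd}\,\gamma-A_{bc}G^{cd}\gamma_d\,dz_b\big)\wedge\beta.$$
The second identity, applied to $d\beta=-Q(dX\wedge dd^cX)$, gives $d\beta=\vartheta_0\wedge\beta$ with
$$\vartheta_0=-Q(\tau,dX)+G^{cd}Q(X_{bc},X_d)\,dz_b=-Q(\tau,dX)+\tfrac12\,d\log\det G.$$
The first gives $d\eta_a\wedge\beta=\frac12p_a(\tau)\beta^2$. Since $\omega^2=\beta^2+2\beta\wedge\eta_1\wedge\eta_2$, we obtain
$$\vartheta=\vartheta_0+p_1(\tau)\eta_2-p_2(\tau)\eta_1.$$

The $(3,0)$-form $\Phi=(dz_1+id\theta_1)\wedge(dz_2+id\theta_2)\wedge(\eta_1+i\eta_2)$ is closed, hence holomorphic. Its norm is a constant times $(\det G)^{-1/2}$. Thus
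$$J(\vartheta+d\log|\Phi|)=-Q(\tau,d^cX)-p_a(\tau)\eta_a.$$
By Remark \ref{tau}, $\tau$ is a constant $\kappa\in\Pi$. The differential of the right hand side is then $-Q(\kappa,dd^cX)-p_a(\kappa)\,p_a(dd^cX)=0$. We conclude by \eqref{rhoB} and Lemma \ref{skt}.
\end{proof}

\begin{prop}[Gradient graphs]\label{graph}
Let $u\in C^\infty(\RR^2)$ have Hessian $S=D^2u$ with $0<S<I$, and let $X_u(x):=(x,2\nabla u-x)$. Then
\begin{itemize}
\item[a)] $X_u$ is spacelike, with induced metric $4S(I-S)$.
\item[b)] If $k\in\RR^2$ and the function
\begin{equation}\label{N}
\cN(u):=\log\det S-\log\det(I-S)-2k\cdot x
\end{equation}
is constant, then $X_u$ is a translator with velocity $(0,k)$.
\item[c)] For the standard projection, the involution $s$ exchanging $\theta$ and $\psi$ is an isometry and satisfies $s^*d^c\omega=-d^c\omega$.
\end{itemize}
\end{prop}

\begin{proof}
Use the standard projection and put $H:=2S-I$.

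\textbf{a)} We have $G=I-H^2=4S(I-S)$.

\textbf{b)} Since $S^{-1}+(I-S)^{-1}=4G^{-1}$, the $x_a$-derivative of $\log\det S-\log\det(I-S)$ is $4G^{bc}u_{abc}=2p_a(\tau)$. Hence $\tau=(0,k)$.

\textbf{c)} Here $\eta=d\psi+Hd\theta$, so the metric is
$$G(dx,dx)+|d\theta|^2+|d\psi|^2+2H(d\theta,d\psi),$$
which is symmetric in $\theta$ and $\psi$. Formula \eqref{torsion} becomes
$$d^c\omega=d\eta_a\wedge(d^cp_a-\eta_a)=-2u_{abc}\,dx_b\wedge d\theta_c\wedge d\psi_a,$$
which is antisymmetric.
\end{proof}

\section{The case of polygonal surfaces}\label{poly}

Let $\Delta$ be a \emph{polygon}, i.e. a closed disc regarded as a smooth surface with corners. Denote its edges, in cyclic order, by $E_j$. Choose smooth functions $t_j\ge0$ on $\Delta$ such that $t_j$ vanishes exactly on $E_j$, to first order.

\begin{defi}\label{polygonal}
A spacelike immersion $X$ of the interior $\Delta^\circ$ is \emph{polygonal}, with \emph{edge vectors} $V_j\in\RR^{2,2}$, if
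\begin{itemize}
\item[a)] each pair $V_j,V_{j+1}$ spans a totally null plane;
\item[b)] $X-\frac12\sum_jV_j\log t_j$ extends smoothly to $\Delta$;
\item[c)] the function $Q(V_j,X)$, which by a) and b) is smooth near $E_j$, is constant along $E_j$;
\item[d)] $G$ is uniformly equivalent to $g_\Delta+\sum_jdt_j^2/t_j$, where $g_\Delta$ is a Riemannian metric on $\Delta$.
\end{itemize}
\end{defi}

Given a projection, let $\varpi:=(z,-p):\RR^{2,2}\to\RR^4$, where $\RR^4$ has coordinates $(\theta,\psi)$. Suppose that $\Lambda\subset\RR^4$ is a lattice such that each pair $\varpi V_j,\varpi V_{j+1}$ is part of a basis of $\Lambda$. Let $M(\Lambda)$ be the quotient of $\Delta\times(\RR^4/2\pi\Lambda)$ obtained by collapsing, over $E_j$, the circle generated by $\varpi V_j$. This is a closed 6-manifold with a $T^4$-action. Over the vertex $E_j\cap E_{j+1}$ a chart is given by
$$\big(\sqrt{t_j}\,e^{i\phi_1},\ \sqrt{t_{j+1}}\,e^{i\phi_2},\ \phi_3,\ \phi_4\big),$$
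where the angles $\phi_1,\dots,\phi_4$ are dual to a basis of $\Lambda$ starting with $\varpi V_j,\varpi V_{j+1}$. Charts over the edges are analogous. By van Kampen's theorem, $\pi_1M(\Lambda)$ is the quotient of $\Lambda$ by the subgroup generated by the $\varpi V_j$.

\begin{prop}[Compactification]\label{compact}
Let $X$ be polygonal and $\Lambda$ as above. Assume that $\Pi$ meets each plane $\mathrm{span}(V_j,V_{j+1})$ only in $0$. Then \eqref{ansatz} extends to a smooth Hermitian structure on $M(\Lambda)$. It is BHE if $X$ is a translator with velocity in $\Pi$.
\end{prop}

\begin{proof}
\textbf{Step 1} Consider a vertex, say $E_1\cap E_2$. By the assumption on $\Pi$, after a linear change of $z$ and $\theta$ we have $z_b(V_j)=\delta_{bj}$ for $j=1,2$. By b), $e^{2z_j}$ is $t_j$ times a smooth positive function. So $e^{2z_1},e^{2z_2}$ are corner coordinates near the vertex. Put
$$\xi_j:=e^{z_j+i\theta_j},\qquad\tilde\psi_a:=\psi_a+\textstyle\sum_jp_a(V_j)\theta_j.$$
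The $\tilde\psi_a$ vanish on $\varpi V_1$ and $\varpi V_2$, so they are independent linear functions of $\phi_3,\phi_4$. Also $\theta_j-\phi_j$ is a linear function of $\phi_3,\phi_4$. Hence $(\xi_1,\xi_2,\tilde\psi_1,\tilde\psi_2)$ are smooth local coordinates on $M(\Lambda)$.

Write $X=z_1V_1+z_2V_2+\tilde X$, where $\tilde X$ is a smooth function of $|\xi_1|^2,|\xi_2|^2$. Then $\eta_a=d\tilde\psi_a+d^cp_a(\tilde X)$ is smooth. Therefore $J$, whose $(1,0)$-forms are spanned by $d\xi_1,d\xi_2,\eta_1+i\eta_2$, extends smoothly.

Set $\ell_j:=Q(V_j,\tilde X)$. By a),
$$\beta=Q(d\tilde X\wedge d^c\tilde X)+\textstyle\sum_j\big(dz_j\wedge d^c\ell_j+d\ell_j\wedge d\theta_j\big).$$
By c), $\ell_j=\mathrm{const}+|\xi_j|^2f_j$ with $f_j$ smooth. So the $j$-th summand equals
$$4f_j|\xi_j|^2dz_j\wedge d\theta_j+|\xi_j|^2dz_j\wedge d^cf_j+df_j\wedge|\xi_j|^2d\theta_j,$$
which is smooth. By d), $G$ is uniformly equivalent to $\sum_j|\xi_j|^2dz_j^2$. Hence $\beta$ is uniformly equivalent to the Euclidean K\"ahler form of the $\xi_j$, and the extension of $\omega$ is positive.

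\textbf{Step 2} Consider an interior point of an edge with edge vector $V$, and coordinates $(t,\sigma)$ in which the edge is $\{t=0\}$. Since $V\notin\Pi$, we may assume $z_1(V)=1$ and $z_2(V)=0$. Then $z_2$ is smooth up to the edge.

The vector $\nu:=\partial_\sigma X$ extends smoothly to the edge. There it satisfies $Q(\nu,V)=0$ by c) and $Q(\nu)>0$ by d). If $z_2(\nu)=0$, then $\nu-z_1(\nu)V$ would be a vector of $\Pi$ on which $Q$ is positive, which is impossible. So $e^{2z_1},z_2$ are coordinates near our point. Now the argument of Step 1 applies, with the single index $j=1$ and with $z_2+i\theta_2$ in place of $\xi_2$.

Integrability and the BHE equations hold on a dense open set by Prop.~\ref{ricci}, hence everywhere.
\end{proof}

\section{On the equation for the potential}\label{pde}

Fix an integer $r\ge1$ and numbers $\lambda_1,\lambda_2>0$. In \eqref{N} we take $k:=(1/\lambda_1,1/\lambda_2)$. From now on $t_a:=e^{2x_a/\lambda_a}$, so that $e^{2k\cdot x}=t_1t_2$, and subscripts on potentials denote $x$-derivatives.

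\subsection{Two models}

\begin{ex}[Product of round spheres]\label{round}
The function
$$u_0:=\sum_a\frac{\lambda_a^2}{4}\int_0^{t_a}\frac{\log(1+t)}{t}\,dt$$
has $\partial_au_0=\frac{\lambda_a}{2}\log(1+t_a)$. Its Hessian is diagonal with entries $S_a:=t_a/(1+t_a)$. Hence $\cN(u_0)=0$.

Parametrize the sphere of radius $\lambda_a$ in $\CC^2$ by
$$\lambda_a(1+t_a)^{-1/2}\big(e^{(x_a+i\alpha_a)/\lambda_a},\ e^{i\alpha'_a/\lambda_a}\big).$$
Its metric is $S_a(1-S_a)dx_a^2+S_a\,d\alpha_a^2+(1-S_a)\,d{\alpha'_a}^2$. A $T^4$-invariant function $\varphi$ on the product $S^3\times S^3$ of the two spheres is a function of $x$. Let $\Delta_a$ be the Laplacian of the $a$-th factor and $\nabla_1\nabla_2\varphi$ the mixed Hessian. Then
\begin{equation}\label{hess}
\Delta_a\varphi=\frac{\varphi_{aa}}{S_a(1-S_a)},\qquad|\nabla_1\nabla_2\varphi|^2=\frac{\varphi_{12}^2}{S_1(1-S_1)S_2(1-S_2)}.
\end{equation}
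With $\mathcal D\varphi:=\Delta_1\varphi\,\Delta_2\varphi-|\nabla_1\nabla_2\varphi|^2$ we get
\begin{equation}\label{outer}
\cN(u_0+\varphi)=\log\frac{1+\sum_a(1-S_a)\Delta_a\varphi+(1-S_1)(1-S_2)\mathcal D\varphi}{1-\sum_aS_a\Delta_a\varphi+S_1S_2\,\mathcal D\varphi}.
\end{equation}
The right hand side is a differential operator with smooth coefficients on all of $S^3\times S^3$. Its linearization at $0$ is the Laplacian.
\end{ex}

Let $\ZZ_r$ act on $S^3\times S^3$ by multiplying the first complex coordinates of the two spheres by $\zeta^{-1}$ and $\zeta$, where $\zeta^r=1$. The open set where both second coordinates are nonzero is $\CC^2\times T^2$, with coordinates $\xi_a:=\lambda_ae^{(x_a+i\alpha_a)/\lambda_a}$ and $\alpha'_a$. The action is free away from $\{0\}\times T^2$. We set $\rho:=|\xi|$ on this open set and $\rho:=\infty$ elsewhere. Notice that $u_0-\rho^2/4$ is smooth in $\xi$ and vanishes to fourth order at $0$.

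Let $Y$ be the minimal resolution of $\CC^2/\ZZ_r$. It is the toric surface whose fan has the primitive generators
$$v_i:=\big((1-i/r)\lambda_1,\ (i/r)\lambda_2\big),\qquad i=0,\dots,r,$$
in the lattice that they generate. The chart $(\xi'_1,\xi'_2)$ of the $i$-th cone is given by
\begin{equation}\label{chart}
x+i\alpha=v_i\log\xi'_1+v_{i+1}\log\xi'_2.
\end{equation}
Let $\hat M$ be the closed manifold obtained from $(S^3\times S^3)/\ZZ_r$ by replacing $(\CC^2/\ZZ_r)\times T^2$ with $Y\times T^2$. It has a $T^4$-action, whose orbit space is a polygon $\Delta$ with interior $\RR^2$. Smooth invariant functions on $\hat M$ are the same as smooth functions on $\Delta$. The polygon has $r+3$ edges: first those of the $r+1$ toric divisors of $Y$, then $\{t_1=\infty\}$, then $\{t_2=\infty\}$. To these edges we assign, in this cyclic order, the vectors
\begin{equation}\label{edges}
V_i:=(v_i,-v_i)\quad(0\le i\le r),\qquad W_a:=(-\lambda_ae_a,-\lambda_ae_a)\quad(a=1,2),
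\end{equation}
where $e_1,e_2$ is the standard basis. Consecutive ones span totally null planes.

\begin{ex}[The ALE metric]\label{ale}
By \cite[Thm.~8.2.3]{Jo}, $Y$ carries a Ricci-flat ALE K\"ahler metric $h$, unique in its K\"ahler class. Outside a compact set it has a potential $\rho^2/4+O(\rho^{-2})$, and the $l$-th derivatives of the error are $O(\rho^{-2-l})$.\footnote{For $r=1$ we take the flat metric on $Y=\CC^2$.} By uniqueness $h$ is $T^2$-invariant. So on the open orbit
$$h=\textstyle\sum_{a,b} w_{ab}(dx_adx_b+d\alpha_ad\alpha_b)$$
for a convex function $w(x)$, which we normalize to have the above expansion.

Near each point of $Y$, $w$ is the sum of a smooth function and an affine function of $x$. The vector fields $\partial_a=\partial/\partial x_a$ are smooth on $Y$, hence so are the moment maps $w_a$. The logarithm of $\det D^2w/(t_1t_2)$ extends to a pluriharmonic function on $Y$ tending to $0$ at infinity. Therefore $\det D^2w=t_1t_2$.

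The dilation $\xi\mapsto\eps\xi$ lifts to an automorphism $\delta_\eps$ of $Y$ preserving the $\partial_a$. We put $h_\eps:=\eps^2(\delta_\eps)_*h$. Its potential $w_\eps:=\eps^2w\circ\delta_\eps^{-1}$ again satisfies $\det D^2w_\eps=t_1t_2$, and $w_\eps=\rho^2/4+O(\eps^4\rho^{-2})$ for $\rho\ge\eps$. Let $\omega_\eps$ be its K\"ahler form. For an invariant function $f$ on $Y$,
\begin{equation}\label{inner}
\cN(w_\eps+f)=\log\frac{(\omega_\eps+dd^cf)^2}{\omega_\eps^2}-\log\det\big(\delta_{ab}-h_\eps(\partial_a,\partial_b)-\partial_a\partial_bf\big)
\end{equation}
wherever the logarithms are defined. The right hand side is a differential operator with smooth coefficients on $Y$.
\end{ex}

\begin{lemma}\label{barrier}
There is a smooth invariant function $b$ on $Y$, comparable to $(1+\rho)^{-1}$, such that $|\nabla^lb|\le C_l(1+\rho)^{-1-l}$ and $\Delta_hb\le-c(1+\rho)^{-3}$ for some $c>0$.
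\end{lemma}

\begin{proof}
Let $\mu:=\lambda_1w_1+\lambda_2w_2$. On invariant functions $\Delta_h=\sum w^{ab}\partial_a\partial_b$. Differentiating $\log\det D^2w=2k\cdot x$ therefore gives $\Delta_h\mu=4$. At infinity $\mu=\rho^2/2+O(\rho^{-2})$ and $|\nabla\mu|^2=\rho^2+O(\rho^{-2})$. So for a large constant $A$, the function $m:=\mu+A$ is comparable to $(1+\rho)^2$ and satisfies $|\nabla m|^2\le2m$. Then $b:=m^{-1/2}$ has
$$\Delta_hb=-2m^{-3/2}+\tfrac34m^{-5/2}|\nabla m|^2\le-\tfrac12m^{-3/2}.$$
The derivative bounds follow from the expansion of $w$.
\end{proof}

\subsection{Gluing the models}

\begin{thm}[Existence of polygonal translators]\label{exist}
There is $u\in C^\infty(\RR^2)$ with $0<D^2u<I$ such that $\cN(u)$ is constant and $X_u$ is polygonal on $\Delta$ with edge vectors \eqref{edges}.
\end{thm}

\begin{proof}
We use a small number $\rho_0>0$, to be fixed in Step 2, and then let $\eps$ be much smaller. Constants do not depend on $\eps$. All functions are $T^4$-invariant. We divide the proof in four steps.

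\textbf{Step 1} (The approximate solution.) Put $R:=\eps^{2/3}$ and $\varrho:=\max(\eps,\min(\rho,1))$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$u_\eps:=w_\eps+e_\eps,\qquad e_\eps:=\chi(\rho/R)(u_0-w_\eps).$$
Then $u_\eps=u_0$ for $\rho\ge2R$. For $\rho\ge R$ we have $\eps^4\rho^{-2}\le\rho^4$. Hence $|\nabla^le_\eps|\le C_l\varrho^{4-l}$ on $\{\rho\le1\}$, with respect to $h_\eps$.

For $q\in Y$ with $\rho(q)\le2\rho_0$, let $B_q$ be the ball about $q$ of a small fixed radius for the metric $\hat h:=\varrho(q)^{-2}h_\eps$. These balls have uniformly bounded geometry, and on them the fields $\partial_a$ are uniformly bounded with all derivatives. Fix $\gamma\in(0,1)$ and set
\begin{align*}
\|\varphi\|_2&:=\|\varphi\|_{C^{2,\gamma}(\{\rho\ge\rho_0\})}+\sup_q\varrho(q)\,\|\varphi\|_{C^{2,\gamma}(B_q)},\\
\|f\|_0&:=\|f\|_{C^{0,\gamma}(\{\rho\ge\rho_0\})}+\sup_q\varrho(q)^3\|f\|_{C^{0,\gamma}(B_q)}.
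\end{align*}
The first terms use the round product metric and the second ones use $\hat h$.

By \eqref{outer} and \eqref{inner}, $\cN(u_\eps+\varphi)$ extends to a function on $\hat M$ when $\varphi$ is small. Write
$$\cN(u_\eps+\varphi)=\cN(u_\eps)+L\varphi+\cQ(\varphi),$$
where $L$ is the linearization. On $\{\rho\ge2R\}$, $L$ is the Laplacian of the round product metric.

On $B_q$ write $f=\varrho(q)^2\hat f$ and let $\hat\omega$ be the K\"ahler form of $\hat h$. Then \eqref{inner} reads
$$\cN(w_\eps+f)=\log\frac{(\hat\omega+dd^c\hat f)^2}{\hat\omega^2}-\log\det\Big(\delta_{ab}-\varrho(q)^2\big(\hat h(\partial_a,\partial_b)+\partial_a\partial_b\hat f\big)\Big).$$
This is a smooth function of the 2-jet of $\hat f$, with uniform bounds when that jet is small. We have $\hat e_\eps=O(\varrho(q)^2)$ with all derivatives, and $\|\hat\varphi\|_{C^{2,\gamma}(B_q)}\le\varrho(q)^{-3}\|\varphi\|_2$. This has three consequences.

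First, $\cN(u_\eps)=O(\varrho(q)^2)$ in $C^{0,\gamma}(B_q)$. Since it vanishes for $\rho\ge2R$,
\begin{equation}\label{error}
\|\cN(u_\eps)\|_0\le CR^5=C\eps^{10/3}.
\end{equation}
Second, on $\{\rho\le2\rho_0\}\subset Y$ the operator $L$ is elliptic, has no term of order zero, and
\begin{equation}\label{close}
|L\varphi-\Delta_{h_\eps}\varphi|\le C\big(\varrho^2|\nabla^2\varphi|+\varrho|\nabla\varphi|\big),
\end{equation}
with $C$ independent also of the small number $\rho_0$. Third, there is $c_0>0$ such that, if $\|\varphi\|_2,\|\varphi'\|_2\le c_0\eps^3$, then
\begin{equation}\label{quad}
\|\cQ(\varphi)-\cQ(\varphi')\|_0\le C\eps^{-3}\big(\|\varphi\|_2+\|\varphi'\|_2\big)\|\varphi-\varphi'\|_2.
\end{equation}
On $\{\rho\ge\rho_0\}$ this last estimate follows from \eqref{outer}.

\textbf{Step 2} (The linear problem.) Let $b_\eps:=\eps^{-1}b\circ\delta_\eps^{-1}$, with $b$ as in Lemma \ref{barrier}. It is comparable to $\varrho^{-1}$ on $\{\rho\le1\}$. By \eqref{close} we can fix $\rho_0$ so small that, for some $c'>0$,
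\begin{equation}\label{super}
Lb_\eps\le-c'\varrho^{-3}\quad\text{on }\{\rho\le2\rho_0\}.
\end{equation}

Fix a point $q_0$ with $\rho(q_0)>2\rho_0$. We claim that the map
$$(\varphi,c)\mapsto L\varphi-c,\qquad\varphi\in C^{2,\gamma},\quad\varphi(q_0)=0,\quad c\in\RR,$$
is an isomorphism onto the invariant $C^{0,\gamma}$ functions, and that for small $\eps$
\begin{equation}\label{inverse}
\|\varphi\|_2+|c|\le C\|L\varphi-c\|_0.
\end{equation}

The operator $L$ is the restriction to invariant functions of an invariant elliptic operator on $\hat M$ with no term of order zero. To obtain one, patch $L+\sum_a\partial_{\alpha'_a}^2$ on the inner region with the round Laplacian on the outer region. For that operator the analogous map is injective, by the strong maximum principle, and has index zero. Averaging solutions over the torus proves the first claim.

If \eqref{inverse} failed, we would find $\eps_j\to0$ and $(\varphi_j,c_j)$ with $\|\varphi_j\|_2+|c_j|=1$ and $\|L\varphi_j-c_j\|_0\to0$. A subsequence converges, in $C^2$ on compact subsets of $\{\rho>0\}$, to a pair $(\varphi,c)$. The function $\varphi$ lifts to $S^3\times S^3$ minus the torus $\{\rho=0\}$. There it satisfies $(\Delta_1+\Delta_2)\varphi=c$, and $|\varphi|\le C/\rho$ near the torus. The torus has codimension four, so cutting off at distance $\delta$ from it changes the weak form of the equation by $O(\delta)$. Hence the equation holds on all of $S^3\times S^3$. This forces $c=0$ and $\varphi\equiv\varphi(q_0)=0$.

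Thus $\|L\varphi_j\|_0\to0$, and $\varphi_j\to0$ uniformly on $\{\rho\ge\rho_0\}$. The maximum principle on $\{\rho\le2\rho_0\}$, with the barrier \eqref{super}, gives $\sup\varrho|\varphi_j|\to0$. The Schauder estimates on the balls $B_q$ and on the outer region give $\|\varphi_j\|_2\to0$. This is a contradiction.

\textbf{Step 3} (The nonlinear problem.) Send $\varphi$ to the function $\varphi'$ determined by $\varphi'(q_0)=0$ and $L\varphi'-c=-\cN(u_\eps)-\cQ(\varphi)$. By \eqref{error}, \eqref{quad} and \eqref{inverse}, for a large constant $C_1$ and small $\eps$ this map preserves the ball $\{\|\varphi\|_2\le C_1\eps^{10/3}\}$ and has Lipschitz constant $O(\eps^{1/3})$ on it. Let $\varphi$ be its fixed point and $u:=u_\eps+\varphi$. Then $\cN(u)$ is constant.

The $C^{2,\gamma}$ norms of $\hat\varphi$ on $B_q$ and of $\varphi$ on the outer region are $O(\eps^{1/3})$. So the equations given by \eqref{outer} and \eqref{inner} are elliptic at our solution, and $\varphi$ is smooth on $\hat M$.

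\textbf{Step 4} (Behaviour at the boundary.) Let $S=D^2u$. We check that $0<S<I$ and that b), c), d) of Def.~\ref{polygonal} hold.

On $\{\rho\le2\rho_0\}$ the form $\omega_\eps+dd^c(e_\eps+\varphi)$ is a smooth K\"ahler form close to $\omega_\eps$, and $S$ is the Gram matrix of $\partial_1,\partial_2$ for its metric. So $0<S\le\frac12I$ on the open orbit, as $\rho_0$ is small. Hence $4S(I-S)$ is uniformly equivalent to $S$, which in the chart \eqref{chart} is uniformly equivalent to $(d|\xi'_1|)^2+(d|\xi'_2|)^2$. This gives d). In the same chart
$$X_u=V_i\log|\xi'_1|+V_{i+1}\log|\xi'_2|+(0,2\nabla u),$$
and $\nabla u$ is smooth, which gives b). The function $Q(V_i,X_u)=2v_i\cdot\nabla u$ is a moment map for the circle fixing the $i$-th divisor. So it is constant on that divisor, which gives c).

On $\{\rho\ge\rho_0\}$ let $D:=\mathrm{diag}(S_a(1-S_a))$. By \eqref{hess} we have $-\frac12D\le D^2\varphi\le\frac12D$ for small $\eps$. So $S$ and $I-S$ are positive and uniformly equivalent to $D^2u_0$ and $I-D^2u_0$. Therefore $S(I-S)=(S^{-1}+(I-S)^{-1})^{-1}$ is uniformly equivalent to $D$, the quotient metric of the round product. This gives d). The $(x_a,y_a)$-components of $X_u$ are
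$$\Big(\tfrac{\lambda_a}{2}\log t_a,\ \ \lambda_a\log(1+t_a)-\tfrac{\lambda_a}{2}\log t_a+2\varphi_a\Big).$$
Here $\varphi_a=\frac{2}{\lambda_a}t_a\partial\varphi/\partial t_a$ is smooth and vanishes on the edges $t_a=0$ and $t_a=\infty$. These edges have defining functions $t_a$ and $1/t_a$, so b) holds. Finally, the pairings of $X_u$ with the corresponding edge vectors are
$$\lambda_a\big(\lambda_a\log(1+t_a)+2\varphi_a\big)\quad\text{and}\quad\lambda_a\big(\lambda_a\log(1+1/t_a)+2\varphi_a\big).$$
They vanish on the respective edges, which gives c).
\end{proof}

\section{The case of connected sums}\label{sums}

To identify our manifolds we use two theorems of Oh \cite{Oh1,Oh2}. Let $N$ be a closed simply connected spin manifold of dimension $d\in\{5,6\}$, with a smooth effective $T^{d-2}$-action whose orbit space is a polygon with $m\ge4$ edges. Then $N$ is diffeomorphic to $(m-3)(S^2\times S^3)$ if $d=5$, and to $(m-4)(S^2\times S^4)\,\#\,(m-3)(S^3\times S^3)$ if $d=6$.

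\begin{thm}[BHE metrics on connected sums]\label{main}
Let $r\ge1$.
\begin{itemize}
\item[a)] The manifold $M_r=(r-1)(S^2\times S^4)\,\#\,r(S^3\times S^3)$ carries a generalized K\"ahler structure $(g,J_+,J_-)$ such that both $(g,J_+)$ and $(g,J_-)$ are BHE.
\item[b)] The manifold $M'_r=S^1\times r(S^2\times S^3)$ carries a BHE structure.
\end{itemize}
\end{thm}

\begin{proof}
Take $\lambda_1=\sqrt{2r+1}$ and $\lambda_2=1$. Let $u$ be given by Thm.~\ref{exist}. By Prop.~\ref{graph}, $X_u$ is a polygonal translator with velocity $\kappa=(0,k)$.

Let $\hat\Lambda\subset\RR^{2,2}$ be the group generated by the edge vectors \eqref{edges}. Put $U:=V_1-V_0$, so that $V_i=V_0+iU$. Then $\hat\Lambda$ is a lattice with basis $V_0,U,W_1,W_2$. Each of the consecutive pairs
\begin{equation}\label{pairs}
(V_i,V_{i+1}),\qquad(V_r,W_1),\qquad(W_1,W_2),\qquad(W_2,V_0)
\end{equation}
is part of a basis of $\hat\Lambda$.

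\textbf{a)} Use the standard projection. Its kernel $\Pi$ contains $\kappa$ and is negative definite, so it meets every null plane trivially. The map $\varpi$ is an isomorphism. With $\Lambda:=\varpi\hat\Lambda$, Prop.~\ref{compact} gives a BHE structure $(g,J_+)$ on $M(\Lambda)$.

This manifold is simply connected, since the edge vectors generate $\hat\Lambda$. Its canonical bundle is flat, hence topologically trivial, so it is spin. The polygon has $r+3$ edges. By Oh's theorem $M(\Lambda)$ is diffeomorphic to $M_r$.

We have $\varpi V_i=(v_i,v_i)$ and $\varpi W_a=(-\lambda_ae_a,\lambda_ae_a)$. The involution $s$ of Prop.~\ref{graph} c) fixes the first vectors and changes the sign of the second ones. So it preserves $\Lambda$ and each collapsing circle, and induces a diffeomorphism of $M(\Lambda)$. By continuity this is an isometry which reverses $d^c_+\omega_+$. Hence $J_-:=s^*J_+$ completes $(g,J_+)$ to a generalized K\"ahler structure, and $(g,J_-)$ is BHE as well.

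\textbf{b)} Consider the lattice vector
$$n:=W_1+W_2-2V_0-(2r+1)U=W_1+W_2+\tfrac1rV_0-\tfrac{2r+1}{r}V_r.$$
Every edge vector has pairing $1$ with $\kappa$, so $Q(n,\kappa)=0$. Among $V_0,V_r,W_1,W_2$ the only nonzero pairings are $Q(V_0,W_1)=-2\lambda_1^2$ and $Q(V_r,W_2)=-2\lambda_2^2$. Hence
$$Q(n)=-\tfrac4r\big(\lambda_1^2-(2r+1)\lambda_2^2\big)=0.$$
Let $z:\RR^{2,2}\to\RR^2$ be a surjection with kernel $\Pi:=\mathrm{span}(\kappa,n)$. Let $p_1$ be a linear function with $p_1(\kappa)=|k|$ and $p_1(n)=0$, and let $p_2:=0$. Then $(z,p)$ is a projection. The map $\varpi$ has kernel $\RR n$ and image $\{\psi_2=0\}$.

The group $\varpi\hat\Lambda\cong\hat\Lambda/\ZZ n$ is a lattice in that image. It has the two bases $V_0,U,W_1$ and $V_0,U,W_2$, and in it $W_1+W_2=2V_0+(2r+1)U$. Each pair in \eqref{pairs} is part of a basis of it. For $(W_1,W_2)$ this holds because $2$ and $2r+1$ are coprime, and for the other pairs it is clear. In particular $n$ lies in none of the null planes spanned by these pairs. The null vectors of $\Pi$ are the multiples of $n$, so $\Pi$ meets those planes trivially.

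Let $\Lambda$ be generated by $\varpi\hat\Lambda$ and the unit vector of the $\psi_2$-axis. Prop.~\ref{compact} gives a BHE structure on $M(\Lambda)=N\times S^1$. Here $N$ is a simply connected 5-manifold with a $T^3$-action over a polygon with $r+3$ edges. A flat line bundle on a manifold with fundamental group $\ZZ$ is topologically trivial, so $N$ is spin. By Oh's theorem $N$ is diffeomorphic to $r(S^2\times S^3)$.
\end{proof}

\begin{cor}
There are infinitely many diffeomorphism types of compact simply connected non-K\"ahler BHE threefolds. In every complex dimension $n\ge3$ there are infinitely many diffeomorphism types of compact non-K\"ahler BHE manifolds with free abelian fundamental group.
\end{cor}

\begin{proof}
We have $b_2(M_r)=r-1$. All products of two classes in $H^2(M_r)$ vanish. Hence no degree two class of $M_r\times T^{2n-6}$ has nonzero $n$-th power, and this manifold has no K\"ahler metric. A product of a BHE manifold with a flat complex torus is BHE.
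\end{proof}

\begin{remark}
For $r\ge2$ our metrics are not Bismut-flat. Indeed the universal cover of a compact Bismut-flat manifold is a Lie group \cite{WYZ}, so its second homotopy group vanishes. Compact BHE manifolds are steady solitons for the generalized Ricci flow \cite{GJS}. So Thm.~\ref{main} also provides such solitons on infinitely many simply connected 6-manifolds.
\end{remark}

\begin{remark}
Thm.~\ref{exist} is perturbative: the exceptional curves of $Y$ are taken small. We make no claim about large exceptional curves, nor about a second complex structure on $M'_r$.
\end{remark}

\end{document}
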